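\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\umd}{\mathrm{UMD}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\CZ}{\mathrm{CZ}}

\begin{document}
\title[Linear bounds for singular integrals]{Linear bounds for symmetric and antisymmetric singular integrals in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Geiss, Montgomery-Smith and Saksman proved that the norm of a smooth, homogeneous, non-constant multiplier on $L^p_X$ is comparable to the UMD-constant of $X$ if the multiplier is even, and to the norm of the Hilbert transform if it is odd. We show that the upper bounds hold for all symmetric, respectively antisymmetric, Calder\'on--Zygmund operators with a Dini kernel, in every dimension and without cancellation assumptions. For convolution operators H\"ormander's integral condition suffices, and the bounds are two-sided as soon as the multiplier has no limit at zero or has no limit at infinity. In particular, H\"ormander's multiplier theorem with $s>d/2$ derivatives holds in every UMD-space.
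\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Banach space and $p\in(1,\infty)$. Denote by $\umd_p(X)$ the least $c$ such that
\[
\Big\|\sum_k\alpha_kD_k\Big\|_{L^p_X}\le c\,\Big\|\sum_kD_k\Big\|_{L^p_X}
\]
for all finite martingale difference sequences $(D_k)$ and all signs $\alpha_k$, and by $\HT_p(X)$ the norm of the Hilbert transform $\mathcal H$ on $L^p_X(\R)$. By the work of Burkholder \cite{Burk} and Bourgain \cite{Bou}, each of these constants is at most a fixed multiple of the square of the other. If they are finite, $X$ is called a UMD-space.

Geiss, Montgomery-Smith and Saksman \cite[Theorems 3.1 and 4.1]{GMS} found two classes of operators for which no square is lost. For a smooth non-constant multiplier $m$, homogeneous of order zero, the norm of $T_m$ on $L^p_X(\R^d)$ is comparable to $\umd_p(X)$ if $m$ is even, and to $\HT_p(X)$ if $m$ is odd. They asked whether the two constants are themselves comparable. Lorist and van Neerven \cite{LvN} have recently shown that they are not: both quadratic estimates are sharp.

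It remains to find out which constant governs a general singular integral. Figiel's $T1$ theorem \cite{Fig} gives the bound $C\,\umd_p(X)^2$. Pott and Stoica \cite{PS} obtained $C\,\umd_p(X)$ for symmetric kernels on the real line, provided that the H\"older exponent of the kernel exceeds $1/2$ and $T1\in L^\infty$. On the odd side, Domelevo and Petermichl \cite{DP} found a dyadic shift whose norm is comparable to $\HT_p(X)$.

We show that symmetry alone decides the matter. Let $T$ have the kernel $K$, and let $T^t$ be its transpose. We consider two classical hypotheses. The first is the \emph{Dini condition}: for $|x-x'|\le|x-y|/2$,
\begin{equation}\label{dini}
|K(x',y)-K(x,y)|+|K(y,x')-K(y,x)|\le\omega\Big(\frac{|x-x'|}{|x-y|}\Big)\frac1{|x-y|^d},
\end{equation}
where $\omega$ is non-decreasing and $\int_0^1\omega(t)\,dt/t<\infty$. The second is \emph{H\"ormander's condition} for convolution kernels:
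\begin{equation}\label{hor}
K(x,y)=k(x-y),\qquad H(k):=\sup_{h\neq0}\int_{|x|>2|h|}|k(x+h)-k(x)|\,dx<\infty .
\end{equation}

\begin{theorem}\label{th:main}
Let $T$ be bounded on $L^2(\R^d)$, $d\ge1$, with a kernel satisfying \eqref{dini} or \eqref{hor}. There is a constant $C(T)$ such that, for all $p\in(1,\infty)$ and all Banach spaces $X$,
\[
\|T\|_{L^p_X\to L^p_X}\le C(T)\cdot
\begin{cases}
\umd_p(X)&\text{if }T^t=T,\\
\HT_p(X)&\text{if }T^t=-T,\\
\umd_p(X)+\HT_p(X)&\text{in general.}
\end{cases}
\]
\end{theorem}

By \cite{GMS}, each of the three bounds is attained, up to a constant and for all $X$ at once, by a single operator. By \cite{LvN}, neither term of the last bound can be omitted. For convolution operators we also extend the lower bounds of \cite{GMS}.

\begin{theorem}\label{th:two}
Let $T_m$ be a bounded convolution operator on $L^2(\R^d)$ satisfying \eqref{hor}. Assume that at least one of the limits of $m(\xi)$, as $\xi\to0$ and as $|\xi|\to\infty$, fails to exist. Then, with constants depending on $m$ only,
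\[
\|T_m\|_{L^p_X\to L^p_X}\sim\umd_p(X)\ \text{ if $m$ is even},\qquad
\|T_m\|_{L^p_X\to L^p_X}\sim\HT_p(X)\ \text{ if $m$ is odd}.
\]
\end{theorem}

The smooth homogeneous multipliers of \cite{GMS} are a special case.

As far as we know, even the boundedness of $T$ on $L^p_X$ for all UMD-spaces is new under either hypothesis. The earlier results need an additional logarithmic weight in \eqref{dini} (see \cite{Fig,AMV}) or in \eqref{hor} (see \cite{HW}, where the kernels may be operator-valued). The scalar $T1$ theorem was long known only with such a weight \cite{DYY,GH}, and was proved under the plain Dini condition very recently by Li \cite{Li}. For multipliers, Hyt\"onen \cite{Hyt} obtained a theorem in which the number of derivatives depends on the type and cotype of $X$, and noted that no reason is known why H\"ormander's theorem \cite{Hor} should fail in any UMD-space. It does not fail:

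\begin{corollary}\label{cor:hor}
Let $\psi\in C_0^\infty(\R^d\setminus\{0\})$ equal $1$ for $1/2\le|\xi|\le2$, and assume that $\sup_{t>0}\|\psi\,m(t\,\cdot)\|_{H^s}<\infty$ for some $s>d/2$. Then $T_m$ satisfies the bounds of Theorem \ref{th:main}. In particular, it is bounded on $L^p_X(\R^d)$ for every UMD-space $X$.
\end{corollary}

The proof uses the Bellman function method, as does \cite{PS}; functions of this kind for the Hilbert transform were studied in \cite{OY}. The Gaussian descriptions of the two constants in \cite{GMS} produce a convex function whose Hessian dominates a certain bilinear form. The main point is that the Taylor remainder of this function can take over the role that the square plays in $L^2$-theory, even for paraproducts (Lemmas \ref{le:three} and \ref{le:para}). We then use the standard multiscale splitting of $T$ \cite{Fig,BCR} over random dyadic cubes \cite{NTV2}. The logarithms disappear because the scales are grouped according to the size of the modulus of continuity of the kernel. A related grouping of scales was used for rough kernels in \cite{HRT}.

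Section \ref{se:def} fixes the notation and prepares the kernels. Section \ref{se:main} contains the main result, Theorem \ref{th:3.1}, which includes Theorem \ref{th:main}. Multipliers are treated in Section \ref{se:mult}. Section \ref{se:rem} discusses sharpness and the cases left open. As in \cite{GMS}, we work with an operator $S:X\to Y$ in place of the identity of $X$.

\section{Definitions and preliminary results}\label{se:def}

On $\R^d$ we use the maximum norm $|x|$; the choice of norm does not affect the classes \eqref{dini} and \eqref{hor}. Cubes have sides parallel to the axes. The letter $C$ denotes constants that depend on $d$ only. Banach spaces are real, and scalar operators preserve real functions. The complex case follows by taking real and imaginary parts.

\medskip\noindent\textbf{Vector-valued operators.}
For $S\in L(X,Y)$ and $T\in L(L^2(\R^d))$, let $\|T\otimes S\|_p$ be the norm of $T\otimes S$ from $L^p_X$ to $L^p_Y$. It is computed on bounded, compactly supported functions with values in finite-dimensional subspaces. We put $\HT_p(S):=\|\mathcal H\otimes S\|_p$. Further, $\umd_p(S)$ is the least $c$ such that $\|\sum\alpha_kSD_k\|_{L^p_Y}\le c\|\sum D_k\|_{L^p_X}$ for all signs and all Walsh--Paley martingale differences. For $S=\mathrm{Id}_X$ these are the constants of the introduction.

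\medskip\noindent\textbf{Gaussian martingale transforms.}
Let $\gamma_1,\tilde\gamma_1,\gamma_2,\tilde\gamma_2,\dots$ be independent standard Gaussian variables. A finite sequence is \emph{predictable} if its $n$-th term is a bounded Borel function of $(\gamma_l,\tilde\gamma_l)_{l<n}$ with values in a finite-dimensional space. Let $c_\pm$ be the least constant such that
\begin{equation}\label{gauss}
\Big\|\sum_n(Sx_n\tilde\gamma_n\pm S\tilde x_n\gamma_n)\Big\|_{L^p_Y}\le c_\pm\Big\|\sum_n(x_n\gamma_n+\tilde x_n\tilde\gamma_n)\Big\|_{L^p_X}
\end{equation}
for all predictable $(x_n,\tilde x_n)$. By \cite[Theorems 3.1 and 4.1, Lemma 3.6]{GMS},
\begin{equation}\label{cpm}
c_+=\umd_p(S),\qquad c_-=\HT_p(S),
\end{equation}
and the constants do not change if only continuous coefficients are allowed. (For $c_+$, note that the matrix exchanging $\gamma_n$ and $\tilde\gamma_n$ is orthogonally equivalent to $\mathrm{diag}(1,-1)$.)

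\medskip\noindent\textbf{Dyadic cubes.}
Let $(\varepsilon_l)_{l\in\Z}$ be independent and uniformly distributed on $\{0,1\}^d$. Let $\D_i$ consist of the cubes $2^i([0,1)^d+\nu)+\sum_{l<i}2^l\varepsilon_l$, $\nu\in\Z^d$. These partitions are nested, and the shift of $\D_i$ is uniformly distributed on $[0,2^i)^d$. We write $F_Q$ for the mean of $F$ over $Q$, $E_i$ for the conditional expectation given $\D_i$, and $\Delta_i:=E_{i-1}-E_i$.

\medskip\noindent\textbf{Kernels.}
An operator $T\in L(L^2(\R^d))$ \emph{has the kernel} $K$ if $K$ is locally integrable off the diagonal and $Tu(x)=\int K(x,y)u(y)\,dy$ for a.e.\ $x\notin\operatorname{supp}u$, whenever $u$ is bounded with compact support. We identify integral operators with their kernels and use the Schur norm
\[
\|A\|_*:=\max\Big\{\operatorname*{ess\,sup}_x\int|A(x,y)|\,dy,\ \operatorname*{ess\,sup}_y\int|A(x,y)|\,dx\Big\}.
\]
For $j\ge i+2$ let
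\[
\mu_K(i,j):=\sup_{|u|,|v|\le2^i}\big\|1_{\{2^j<|x-y|\le2^{j+1}\}}\big(K(x+u,y+v)-K(x,y)\big)\big\|_* .
\]
Integral moduli of this type go back to Meyer \cite{Mey}. With $Q$ ranging over all cubes, put
\[
[K]:=\sup_i\sum_{j\ge i+2}\mu_K(i,j),\qquad
\tau(T):=\sup_Q\frac{\|T1_Q\|_2+\|T^t1_Q\|_2}{|Q|^{1/2}},
\]
and $\|T\|_{\CZ}:=[K]+\tau(T)$. Clearly $\tau(T)\le2\|T\|_{L^2\to L^2}$.

\begin{lemma}\label{le:ex}
Under \eqref{dini} one has $[K]\le C\int_0^1\omega(t)\,dt/t$. Under \eqref{hor} one has $[K]\le C\,H(k)$.
\end{lemma}

\begin{proof}
In the first case, moving one variable at a time gives $\mu_K(i,j)\le C\omega(2^{i-j+1})$. In the second case put $r=2^{i+1}$. Then
\[
\mu_K(i,j)=\sup_{|h|\le r}\int_{2^j<|x|\le2^{j+1}}|k(x+h)-k(x)|\,dx\le H(k),
\]
which takes care of $j=i+2$ and $j=i+3$. Inserting $k(x+w)$, averaging over $|w|\le r$ and changing variables, we also get
\[
\mu_K(i,j)\le Cr^{-d}\int_{|w|\le2r}\int_{2^{j-1}<|x|\le2^{j+2}}|k(x+w)-k(x)|\,dx\,dw .
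\]
For $j\ge i+4$ the inner domains lie in $\{|x|>2|w|\}$, and each point belongs to at most three of them. So we can sum over $j$.
\end{proof}

Fix an even $\chi\in C_0^\infty(\R^d)$ with $0\le\chi\le1$, $\chi(x)=1$ for $|x|\le1$, and $\chi(x)=0$ for $|x|\ge2$. Put
\[
K_j(x,y):=K(x,y)\big(\chi(2^{-j}(x-y))-\chi(2^{1-j}(x-y))\big),\qquad T_l:=T-\sum_{j>l}K_j .
\]
Applied to a bounded function with compact support, the sum is locally finite. An operator $B$ has \emph{range} $r$ if $Bu$ vanishes a.e.\ at distance at least $r$ from $\operatorname{supp}u$. Both $K_l$ and $T_l$ have range $2^{l+1}$. For such operators $B1$ and $B^t1$ are well defined.

\begin{lemma}\label{le:pieces}
Assume that $\|T\|_{\CZ}\le1$. The following holds for $T$ and for $T^t$.
\begin{enumerate}
\item[(i)] There are numbers $\eta_j(i)>0$, $i\le j-4$, non-decreasing in $i$, such that $\sum_{j\ge i+4}\eta_j(i)\le C$ for every $i$ and
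\[
\|K_j(x+u,y+v)-K_j(x,y)\|_*\le\eta_j(i)\qquad(|u|,|v|\le2^i).
\]
Consequently $\|E_iK_jE_i-K_j\|_*+\|K_j1-E_iK_j1\|_\infty\le C\eta_j(i)$.
\item[(ii)] $\|T_l1_Q\|_2\le C|Q|^{1/2}$ for every cube $Q$ of side at most $2^{l+3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_y=\{y':|y'-y|\le2^{j-2}\}$. Comparing $K(x,y)$ with its mean over $y'\in Q_y$, which is $T1_{Q_y}(x)/|Q_y|$, we get for a.e.\ $y$
\[
\int_{2^j<|x-y|\le2^{j+1}}|K(x,y)|\,dx\le\mu_K(j-2,j)+C\tau(T)\le C .
\]
The same holds with the variables exchanged. In particular $\|K_j\|_*\le C$.

The difference in (i) is supported in $2^{j-2}<|x-y|\le2^{j+2}$, and the cut-off has Lipschitz constant at most $C2^{-j}$. So we may take
\[
\eta_j(i)=\sum_{n=j-2}^{j+1}\mu_K(i,n)+C2^{i-j}.
\]
The last assertion of (i) follows by averaging over $u$ and $v$.

In (ii), $T_l1_Q$ vanishes outside the $2^{l+1}$-neighbourhood of $Q$. Inside, it equals $T1_Q-\sum_{l<j\le l+5}K_j1_Q$, and each $K_j$ has norm at most $C$ on $L^2$ by Schur's test.
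\end{proof}

\section{The main result}\label{se:main}

Write $T_\pm:=(T\pm T^t)/2$, and read $0\cdot\infty$ as $0$.

\begin{theorem}\label{th:3.1}
Let $T\in L(L^2(\R^d))$ have a kernel with $[K]<\infty$. For all $p\in(1,\infty)$ and all $S\in L(X,Y)$,
\[
\|T\otimes S\|_p\le C\big(\|T_+\|_{\CZ}\,\umd_p(S)+\|T_-\|_{\CZ}\,\HT_p(S)\big),
\]
where $C$ depends on $d$ only.
\end{theorem}

In view of Lemma \ref{le:ex}, this contains Theorem \ref{th:main}. The proof comes at the end of the section, after five auxiliary results.

Let $\sigma$ be a bilinear form on a finite-dimensional real vector space $E$. We call $U\in C^2(E)$ a \emph{majorant} of $\sigma$ if $U(0)=0$, $U'(0)=0$, and
\begin{equation}\label{hess}
2|\sigma(h,k)|\le U''(z)(h,h)+U''(z)(k,k)\qquad(z,h,k\in E).
\end{equation}
A majorant is convex and non-negative, and it is also a majorant of the transposed form. For every $z$, the Taylor remainder
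\[
U_z(h):=U(z+h)-U(z)-U'(z)h
\]
is again a majorant.

The Banach spaces enter only through the first lemma. Let $E=X_0\times Y_0$ with finite-dimensional subspaces $X_0\subset X$ and $Y_0\subset Y'$, and put
\[
\sigma_\pm\big((x,y),(\tilde x,\tilde y)\big):=\langle Sx,\tilde y\rangle\pm\langle S\tilde x,y\rangle,\qquad
\Phi(x,y):=\frac{\|x\|^p}p+\frac{\|y\|^{p'}}{p'} .
\]

\begin{lemma}\label{le:bell}
Fix a sign and assume that $c_\pm<\infty$. For every bounded set $B\subset E$ and every $\epsilon>0$, the form $\sigma_\pm$ has a majorant $U$ with $U\le2c_\pm\Phi+\epsilon$ on $B$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_\pm$ and $c=c_\pm$. A \emph{strategy} is a predictable sequence of pairs $h_n=(x_n,y_n)$, $k_n=(\tilde x_n,\tilde y_n)$ in $E$. For $z\in E$ let $Z=(\xi,\zeta):=z+\sum_n(h_n\gamma_n+k_n\tilde\gamma_n)$. By orthogonality and \eqref{gauss},
\begin{align*}
\E\sum_n\sigma(h_n,k_n)&=\E\Big\langle\sum_n(Sx_n\tilde\gamma_n\pm S\tilde x_n\gamma_n),\zeta\Big\rangle\\
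&\le c\,\|\xi-\E\xi\|_p\|\zeta\|_{p'}\le2c\,\E\Phi(Z).
\end{align*}
So the cost $J(z):=\E[2c\Phi(Z)-\sum_n\sigma(h_n,k_n)]$ of a strategy is a non-negative continuous function of $z$. Let $U^0$ be the infimum of all costs. It is even and upper semicontinuous, and $0\le U^0\le2c\Phi$.

By the Lindel\"of property, $U^0=\inf_nJ_n$ for a sequence of costs, and we may take $J_1=2c\Phi$. Make a first step $(h,k)$, and then follow whichever of the first $N$ strategies is cheapest at the point reached. This is again a strategy. Letting $N\to\infty$, we obtain by dominated convergence
\begin{equation}\label{dp}
U^0(z)+\sigma(h,k)\le\E\,U^0(z+h\gamma_1+k\tilde\gamma_1).
\end{equation}

Let $\rho$ be a smooth even probability density with small support. Then $U^0*\rho$ is smooth and even, has derivatives of polynomial growth, and satisfies \eqref{dp}. Replacing $(h,k)$ by $(th,\pm tk)$ and letting $t\to0$ gives \eqref{hess}. Thus $U:=U^0*\rho-(U^0*\rho)(0)$ is a majorant with $U\le2c\,\Phi*\rho$. It remains to shrink the support of $\rho$.
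\end{proof}

From now on $\sigma$ is an arbitrary bilinear form on a finite-dimensional space $E$.

\begin{lemma}\label{le:three}
If $V$ is a majorant of $\sigma$, then $|\sigma(h,k)|\le8\,(V(h)+V(k))$ for all $h,k\in E$.
\end{lemma}

\begin{proof}
The function $v(s,t)=V(sh+tk)$ is non-negative, and its Laplacian is at least $2|\sigma(h,k)|$. Hence its mean over the circle with centre $(\frac14,\frac14)$ and radius $\frac14$ is at least $|\sigma(h,k)|/32$. This circle lies in the triangle $s,t\ge0$, $s+t\le1$, where $v(s,t)\le sV(h)+tV(k)$ by convexity. So the mean is at most $(V(h)+V(k))/4$.
\end{proof}

Next we estimate paraproducts. Step 1 below extends the Bellman function proof of the Carleson embedding theorem (see \cite{NTV1}) from the square to a general convex function.

\begin{lemma}\label{le:para}
Let $V$ be a majorant of $\sigma$, let $G:\R^d\to E$ be bounded with compact support, and let $r<s$ be integers. Assume that $\int_Q|b-b_Q|^2\le|Q|$ for all $Q\in\D_i$, $i\le s$. Then
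\[
\sum_{r<i\le s}\int|\Delta_ib|\,|\sigma(E_iG,\Delta_iG)|\le C\int V(G).
\]
\end{lemma}

\begin{proof}
After multiplying $b$ by $2^{-d/2}$ we may assume in addition that $|\Delta_ib|\le1$. Write $G_i=E_iG$ and $\Gamma(z):=V'(z)z-V(z)$. If $v(t)=V(tz)$, then $\Gamma(\lambda z)=\int_0^\lambda tv''(t)\,dt$, which is non-negative and non-decreasing in $\lambda\ge0$.

\emph{Step 1.} We claim that
\begin{equation}\label{carl}
\sum_{r<i\le s}\int|\Delta_ib|^2\,\Gamma(G_i/2)\le\int V(G).
\end{equation}
Put $\alpha_i=E_i|\Delta_ib|^2$ and $w_i=1+E_i\sum_{r<l\le i}\alpha_l$. Then $1\le w_i\le2$, $w_r=1$, and $E_iw_{i-1}=w_i-\alpha_i$. The function $\Psi(z,w)=wV(z/w)$ is non-negative and jointly convex for $w>0$. For $1\le w\le2$ it satisfies $\partial_w\Psi=-\Gamma(z/w)\le-\Gamma(z/2)$. By Jensen's inequality,
\[
E_i\Psi(G_{i-1},w_{i-1})\ge\Psi(G_i,w_i-\alpha_i)\ge\Psi(G_i,w_i)+\alpha_i\Gamma(G_i/2).
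\]
Integrating and summing over $i$ gives \eqref{carl}, since $\int\Psi(G_r,1)\le\int V(G)$.

\emph{Step 2.} Let $W(z)=\int_0^{1/4}V(\lambda z)\,d\lambda$. This function is convex and $0\le W\le V$. Write $W_z$ for its Taylor remainder. We claim that
\begin{equation}\label{point}
\epsilon|\sigma(z,h)|\le C\big(\epsilon^2\Gamma(z/2)+W_z(h)\big)\qquad(0\le\epsilon\le1).
\end{equation}
Lemma \ref{le:three}, applied to the majorant $V_{\lambda z}$, gives
\[
\lambda^2\epsilon|\sigma(z,h)|\le8\,V_{\lambda z}(\lambda\epsilon z)+8\,V_{\lambda z}(\lambda h).
\]
Integrate over $0<\lambda<1/4$. The last term yields $8W_z(h)$. For the other one,
\[
V_{\lambda z}(\lambda\epsilon z)=\int_\lambda^{(1+\epsilon)\lambda}\big((1+\epsilon)\lambda-t\big)v''(t)\,dt\le\epsilon\int_\lambda^{(1+\epsilon)\lambda}tv''(t)\,dt .
\]
Only values $t\le1/2$ occur, each for a set of $\lambda$ of length at most $\epsilon$. So this term yields at most $8\epsilon^2\Gamma(z/2)$, which proves \eqref{point}.

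\emph{Step 3.} Apply \eqref{point} with $z=G_i$, $h=\Delta_iG$, $\epsilon=|\Delta_ib|$, integrate, and sum over $i$. The first terms are covered by \eqref{carl}. The second ones telescope, because $\int W_{G_i}(\Delta_iG)=\int W(G_{i-1})-\int W(G_i)$. Their sum is at most $\int W(G_r)\le\int V(G)$.
\end{proof}

Now fix a majorant $U$ of $\sigma$ and a bounded $F:\R^d\to E$ with compact support. Define the energy at scale $2^i$ by
\[
e(i):=\int U\big(F_{x+[0,2^i)^d}\big)\,dx=\E\int U(E_iF),
\]
where $\E$ is the expectation over the dyadic cubes. By convexity, $e$ is non-increasing and $0\le e(i)\le\int U(F)$.

For a scalar operator $B$ put $B[F]:=\sum_{\mu,\nu}\sigma(e_\mu,e_\nu)\langle BF^\mu,F^\nu\rangle$, where $F=\sum F^\mu e_\mu$ in a basis of $E$. For an integral operator this means
\[
B[F]=\iint B(x,y)\,\sigma(F(y),F(x))\,dx\,dy .
\]
If $B$ has finite range, let
\begin{align*}
\Pi_i(B)&:=\int\Delta_i(B1)\,\sigma(E_iF,\Delta_iF)+\int\Delta_i(B^t1)\,\sigma(\Delta_iF,E_iF),\\
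R_i(B)&:=B[E_{i-1}F]-B[E_iF]-\Pi_i(B).
\end{align*}
Both expressions are linear in $B$. The next lemma says that a block of scales costs only the energy lost between its resolution and its range.

\begin{lemma}\label{le:block}
Let $r<s\le j$. Let $B$ be one of the operators $K_l$, $T_l$, and assume that it has range $2^j$. Assume that $A:=E_rBE_r-E_sBE_s$ satisfies $\|A\|_*\le a$ for every choice of the dyadic cubes. Then
\[
\E\Big|\sum_{r<i\le s}R_i(B)\Big|\le Ca\,\big(e(r)-e(j+2)\big).
\]
\end{lemma}

\begin{proof}
For $Q=x+2^j[0,1)^d\in\D_j$ let $\hat Q=x+2^j[-1,3)^d$ and $B_Q=1_QB=1_QB1_{\hat Q}$. Then $R_i(B)=\sum_QR_i(B_Q)$, with finitely many non-zero terms. Multiplication by $1_Q$ or $1_{\hat Q}$ commutes with $E_i$ for $i\le j$. Hence $A_Q:=1_QA$ equals $E_rB_QE_r-E_sB_QE_s$, it is supported in $\hat Q\times\hat Q$, and
\[
A_Q1=(E_r-E_s)B_Q1,\qquad A_Q^t1=(E_r-E_s)B_Q^t1 .
\]
These two functions are bounded by $a$, and
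\begin{equation}\label{blockid}
\sum_{r<i\le s}R_i(B_Q)=A_Q[F]-\sum_{r<i\le s}\Pi_i(A_Q).
\end{equation}

The left side of \eqref{blockid} depends only on the restriction of $E_rF$ to $\hat Q$. It does not change if a constant $z$ is added to $F$ on $\hat Q$. Indeed, both $B_Q[E_{i-1}F]-B_Q[E_iF]$ and $\Pi_i(B_Q)$ then change by
\[
\int B_Q1\,\sigma(z,\Delta_iF)+\int B_Q^t1\,\sigma(\Delta_iF,z).
\]
We may therefore replace $F$ in \eqref{blockid} by $G=(E_rF-F_{\hat Q})1_{\hat Q}$.

Let $V=U_{F_{\hat Q}}$. Lemma \ref{le:three} gives $|A_Q[G]|\le16a\int V(G)$. Lemma \ref{le:para}, for $\sigma$ and its transpose, bounds the paraproducts by $Ca\int V(G)$. Since $G$ has mean zero,
\[
\int V(G)=\int_{\hat Q}U(E_rF)-|\hat Q|\,U(F_{\hat Q}).
\]
Every point lies in exactly $4^d$ of the cubes $\hat Q$, and $\E\sum_Q|Q|\,U(F_{\hat Q})=e(j+2)$. So the expectation of the sum of these integrals over $Q$ is $4^d(e(r)-e(j+2))$.
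\end{proof}

\begin{proposition}\label{pr:main}
For $T$ as in Theorem \ref{th:3.1}, one has $|T[F]|\le C\,\|T\|_{\CZ}\int U(F)$.
\end{proposition}

\begin{proof}
We may assume that $\|T\|_{\CZ}\le1$. As $T$ is bounded on $L^2$, we have $T[E_LF]\to T[F]$ for $L\to-\infty$ and $T[E_MF]\to0$ for $M\to\infty$, boundedly in the choice of the cubes. It is therefore enough to estimate $\E|T[E_LF]-T[E_MF]|$ uniformly in $L<M$.

Choose $N\ge M+4$ so large that $T[E_iF]=T_N[E_iF]$ for all $i\le M$ and all choices of the cubes. For $i\le M$ we have
\begin{equation}\label{split}
T_N=T_{i+3}+\sum_{i+4\le j\le N}K_j .
\end{equation}
Telescoping gives
\[
T[E_LF]-T[E_MF]=\sum_{L<i\le M}\Pi_i(T_N)+\sum_{L<i\le M}R_i(T_{i+3})+\sum_{j\le N}\sum_{i\in I_j}R_i(K_j),
\]
where $I_j=\{i:L<i\le\min(M,j-4)\}$. Put $\delta_l=e(l-1)-e(l)$, so that $\delta_l\ge0$ and $\sum_l\delta_l\le\int U(F)$.

\emph{The paraproducts.} Let $Q\in\D_i$ with $i\le M$. On $Q$ we have $T_{i+3}1=T_{i+3}1_{Q'}$, where $Q'$ is the concentric cube of side $2^{i+6}$. By \eqref{split} and Lemma \ref{le:pieces}, the function $b=T_N1$ satisfies
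\[
\Big(\frac1{|Q|}\int_Q|b-b_Q|^2\Big)^{1/2}\le C+C\sum_{j\ge i+4}\eta_j(i)\le C .
\]
The same holds for $T_N^t1$. By Lemma \ref{le:para}, the first sum is at most $C\int U(F)$ in absolute value.

\emph{The local terms.} Let $l\in\{i-1,i\}$ and $I,J\in\D_l$. On $J\times I$ the kernel of $E_lT_{i+3}E_l$ equals $\langle T_{i+3}1_I,1_J\rangle/|I|^2$. This is at most $C/|I|$ in absolute value by Lemma \ref{le:pieces}(ii), and it vanishes if $\operatorname{dist}(I,J)>2^{i+4}$. So Lemma \ref{le:block} applies with $a=C$, and
\[
\E|R_i(T_{i+3})|\le C\big(e(i-1)-e(i+6)\big).
\]
The sum over $i$ is at most $C\int U(F)$.

\emph{The distant terms.} Fix $j$. Since $\eta_j$ is positive and non-decreasing, the non-empty sets $\{i\in I_j:2^{n-1}<\eta_j(i)\le2^n\}$, $n\in\Z$, partition $I_j$ into intervals $(r_n,s_n]$. By Lemma \ref{le:pieces}(i),
\[
\|E_{r_n}K_jE_{r_n}-E_{s_n}K_jE_{s_n}\|_*\le C\big(\eta_j(r_n)+\eta_j(s_n)\big)\le C2^n .
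\]
As $K_j$ has range $2^{j+1}$, Lemma \ref{le:block} gives
\[
\E\Big|\sum_{i\in I_j}R_i(K_j)\Big|\le C\sum_n2^n\sum_{r_n<l\le j+3}\delta_l .
\]
If $r_n<l$, then $2^{n-1}<\eta_j(r_n+1)\le\eta_j(\min(l,j-4))$. The sum of $2^n$ over these $n$ is thus at most $4\eta_j(\min(l,j-4))$. Summing over $j$, we arrive at the bound
\[
C\sum_l\delta_l\Big(\sum_{j\ge l+4}\eta_j(l)+\sum_{|j-l|\le3}\eta_j(j-4)\Big)\le C\sum_l\delta_l\le C\int U(F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3.1}]
Treating $T_+$ and $T_-$ separately, we may assume that $T^t=\pm T$ and $c_\pm<\infty$. Let $f$ and $g$ be bounded and compactly supported, with values in finite-dimensional subspaces $X_0\subset X$ and $Y_0\subset Y'$, and with $\|f\|_p=\|g\|_{p'}=1$. For $F=(f,g)$ and $\sigma=\sigma_\pm$,
\[
T[F]=\langle(T\otimes S)f,g\rangle\pm\langle(T^t\otimes S)f,g\rangle=2\langle(T\otimes S)f,g\rangle .
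\]
Choose $U$ by Lemma \ref{le:bell}, with the range of $F$ as the bounded set. Since $U(0)=0$ and $\int\Phi(F)=1$, we have $\int U(F)\le2c_\pm+\epsilon|\operatorname{supp}F|$. Proposition \ref{pr:main} and $\epsilon\to0$ give
\[
|\langle(T\otimes S)f,g\rangle|\le C\,\|T\|_{\CZ}\,c_\pm .
\]
Take the supremum over $g$ and $f$, and use \eqref{cpm}.
\end{proof}

\section{Even and odd multipliers}\label{se:mult}

In this section $T_m$ is the convolution operator with multiplier $m\in L^\infty(\R^d)$, and its kernel satisfies \eqref{hor}. As $T_m$ preserves real functions, $m(-\xi)=\overline{m(\xi)}$. Thus $T_m$ is symmetric if $m$ is even, and then $m$ is real. It is antisymmetric if $m$ is odd, and then $m$ is purely imaginary. We shall see that $m$ is continuous off the origin. Let $\Lambda$ be either the set of cluster values of $m(\xi)$ as $\xi\to0$, or the set of its cluster values as $|\xi|\to\infty$. The following result contains Theorem \ref{th:two}.

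\begin{theorem}\label{th:4.1}
Let $c=\umd_p(S)$ if $m$ is even, and $c=\HT_p(S)$ if $m$ is odd. Then
\[
\tfrac12\operatorname{diam}(\Lambda)\,c\le\|T_m\otimes S\|_p\le C\big(\|m\|_\infty+H(k)\big)\,c .
\]
\end{theorem}

For the lower bound we follow Bourgain's transference argument \cite{Bou} in the form used in \cite{GMS}; see \cite{Yar} for continuous homogeneous even multipliers. The first lemma replaces homogeneity.

\begin{lemma}\label{le:slow}
The multiplier $m$ is a.e.\ equal to a function that is continuous on $\R^d\setminus\{0\}$. For every $\zeta\in\R^d$, this function satisfies $m(\xi+\zeta)-m(\xi)\to0$ as $|\xi|\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $\|T_m\|_{\CZ}\le1$. Let $m_l$ be the Fourier transform of $\chi(2^{-l}\cdot)\mathcal F^{-1}m$. It is the convolution of $m$ with a Schwartz approximate identity of width $2^{-l}$. Hence $\|\nabla m_l\|_\infty\le C2^l\|m\|_\infty$, and $m_l\to m$ a.e.\ as $l\to\infty$. Moreover, $m_j-m_{j-1}=\hat k_j$, where $k_j(x-y)=K_j(x,y)$ and $k_j\in L^1$.

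If $|\xi|\ge\pi2^{-i}$, there is an $h$ with $|h|\le2^i$ and $\langle h,\xi\rangle=\pi$. For $j\ge i+4$ this gives
\[
2|\hat k_j(\xi)|\le\|k_j(\cdot+h)-k_j\|_1\le\eta_j(i).
\]
So the series $m=m_l+\sum_{j>l}\hat k_j$ converges uniformly outside every neighbourhood of $0$. This proves continuity. By the Riemann--Lebesgue lemma it also shows that $m-m_l$ vanishes at infinity. Therefore
\[
\limsup_{|\xi|\to\infty}|m(\xi+\zeta)-m(\xi)|\le C2^l|\zeta|\,\|m\|_\infty
\]
for every $l\in\Z$, and we let $l\to-\infty$.
\end{proof}

\begin{lemma}\label{le:trans}
Let $a_1,\dots,a_n\in\Lambda$. Let $u_r,\tilde u_r$ be continuous functions of $(\theta_1,\dots,\theta_{r-1})\in\T^{r-1}$ with values in a finite-dimensional subspace of $X$. Then
\begin{multline*}
\Big\|\sum_{r=1}^n\big(Su_r\operatorname{Re}(a_re^{i\theta_r})+S\tilde u_r\operatorname{Im}(a_re^{i\theta_r})\big)\Big\|_{L^p_Y(\T^n)}\\
\le\|T_m\otimes S\|_p\,\Big\|\sum_{r=1}^n(u_r\cos\theta_r+\tilde u_r\sin\theta_r)\Big\|_{L^p_X(\T^n)} .
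\end{multline*}
\end{lemma}

\begin{proof}
We may assume that $u_r,\tilde u_r$ are trigonometric polynomials. Let $G$ be the sum on the right. It has finitely many frequencies $\nu\in\Z^n$, and the last non-zero entry $\nu_r$ of each is $\pm1$.

Given $\epsilon>0$, we choose $\xi_1,\dots,\xi_n\in\R^d$ so that every $\xi(\nu):=\sum_s\nu_s\xi_s$ is non-zero, and $m(\xi(\nu))$ is within $\epsilon$ of $a_r$ if $\nu_r=1$ and of $\bar a_r$ if $\nu_r=-1$. Lemma \ref{le:slow} makes this possible. For cluster values at infinity we take $\xi_1,\xi_2,\dots$ successively larger. For cluster values at zero we take $\xi_n,\xi_{n-1},\dots$ successively smaller.

It remains to see that the multiplier $\nu\mapsto m(\xi(\nu))$, tensored with $S$, maps $G$ to a function of norm at most $\|T_m\otimes S\|_p\|G\|_p$. This is de Leeuw's argument \cite{deL}. Test $T_m\otimes S$ on
\[
x\mapsto1_{[0,R]^d}(x)\,G\big((\theta_s+\langle\xi_s,x\rangle)_{s=1}^n\big)
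\]
and on the analogous function built from a $Y'$-valued trigonometric polynomial. Average over $\theta$, use H\"older's inequality, and divide by $R^d$. At a frequency $\nu$ the pairing produces a Fej\'er mean of $m$ at $\xi(\nu)$, which tends to $m(\xi(\nu))$ as $R\to\infty$. Finally let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:4.1}]
The upper bound follows from Theorem \ref{th:3.1} and Lemma \ref{le:ex}.

Let $m$ be even and $a,b\in\Lambda$. Apply Lemma \ref{le:trans} to a sequence with values in $\{a,b\}$ and to the sequence with $a$ and $b$ exchanged. Subtracting, we get for all signs $\alpha_r$
\[
|a-b|\,\Big\|\sum_r\alpha_rSu_r\cos\theta_r\Big\|_p\le2\,\|T_m\otimes S\|_p\Big\|\sum_ru_r\cos\theta_r\Big\|_p .
\]
The martingale $M_0=0$, $M_l=M_{l-1}+(1-|M_{l-1}|)\cos\theta_l$ stays in $[-1,1]$, so it converges a.s. Its increments tend to zero, which forces the limit to be a symmetric Bernoulli variable. Given a Walsh--Paley martingale, write its coefficients as polynomials in the Bernoulli variables, and replace these variables by independent copies of $M_l$. The last inequality applies to the result, with $\alpha_r$ constant within each copy. Letting $l\to\infty$ gives $|a-b|\,\umd_p(S)\le2\|T_m\otimes S\|_p$.

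Let $m$ be odd. Then $\Lambda=-\Lambda\subset i\R$, so $a=\frac i2\operatorname{diam}\Lambda$ belongs to $\Lambda$. Lemma \ref{le:trans} with $a_r=a$ gives
\[
|a|\,\Big\|\sum_r(Su_r\sin\theta_r-S\tilde u_r\cos\theta_r)\Big\|_p\le\|T_m\otimes S\|_p\Big\|\sum_r(u_r\cos\theta_r+\tilde u_r\sin\theta_r)\Big\|_p .
\]
As in the proof of \cite[Lemma 4.2]{GMS}, group the variables into blocks of length $l$. Let the coefficients be constant within each block and depend on the sums $(2/l)^{1/2}\sum\cos\theta_r$ and $(2/l)^{1/2}\sum\sin\theta_r$ over the earlier blocks. As $l\to\infty$, the central limit theorem yields \eqref{gauss} with the minus sign for bounded continuous coefficients. Hence $|a|\,c_-\le\|T_m\otimes S\|_p$, and \eqref{cpm} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hor}]
We recall H\"ormander's verification of \eqref{hor}. Let $\kappa_j$ be the kernel of the smooth dyadic piece of $m$ at frequency $2^j$, and let $0<\epsilon<s-d/2$. The inequalities of Cauchy--Schwarz and Bernstein bound
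\[
\int|\kappa_j(x)|(1+2^j|x|)^\epsilon\,dx,\qquad2^{-j}\|\nabla\kappa_j\|_1,\qquad2^{-jd}\|\kappa_j\|_\infty
\]
uniformly in $j$. So $k=\sum_j\kappa_j$ converges in $L^1_{\rm loc}(\R^d\setminus\{0\})$, and $H(k)$ is at most a constant times $\sup_h\sum_j\min\{2^j|h|,(2^j|h|)^{-\epsilon}\}<\infty$. Now Theorem \ref{th:main} applies.
\end{proof}

\section{Additional remarks}\label{se:rem}

The $L^2$-norm of $T$ enters Theorem \ref{th:3.1} only through the testing constant $\tau(T)$, so the theorem is an a priori $T1$ estimate. For such an estimate the Dini condition cannot be weakened, even for $X=Y=\R$ and $p=2$. To see this, let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(t)\,dt/t=\infty$. Let $\varphi\ge0$ be smooth, even and supported in $1\le|x|\le2$, with integral $1$. On $\R$ consider the even kernels
\[
k_N(x)=\cos x\sum_{n=1}^N\omega(2^{-n})\,2^{-n}\varphi(2^{-n}x).
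\]
They vanish for $|x|<2$, and $|k_N(x)|+|k_N'(x)|\le A\,\omega(1/|x|)/|x|$ with $A$ independent of $N$. By concavity, they satisfy the inequality \eqref{dini} with a fixed multiple of $\omega$. Integration by parts shows that $(1+x)\,|\int_x^\infty k_N|$ is bounded uniformly in $x\ge0$ and $N$. This controls $\|k_N*1_Q\|_2/|Q|^{1/2}$ for $|Q|\ge1$, and the uniform bound for $\|k_N\|_2$ does so for $|Q|\le1$. However,
\[
\hat k_N(1)=\frac12\sum_{n=1}^N\omega(2^{-n})\big(1+\hat\varphi(2^{n+1})\big)\longrightarrow\infty .
\]

Some hypothesis on $m$ is also needed in Theorem \ref{th:two}, since convolution with $k\in L^1$ has norm at most $\|k\|_1$ for every $X$.

Two natural cases are not settled here. The first is that of $L^2$-bounded operators, not of convolution type, whose kernels satisfy only H\"ormander's condition in each variable. The condition $[K]<\infty$ asks for more: both variables are moved, and the supremum over the position is taken inside the sum over the annuli. This is what allows us to group the scales in Proposition \ref{pr:main} independently of the position. The second case is that of even homogeneous kernels that violate \eqref{hor}, for instance because their angular part is merely bounded. We do not know whether the linear bounds hold in either case.

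\end{document}
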